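# Quantile shares are universally feasible, with the exact threshold for many agents

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove unconditionally that the $1/5$-quantile share is feasible for every profile of monotone valuations, and that a fair allocation can be found in randomized polynomial time. We also show that, for all sufficiently large numbers $n$ of agents, the largest universally feasible quantile is exactly $(1-1/n)^{n-1}$.

## 1. Introduction

There are $n\ge2$ agents with monotone valuations $V_i:2^{[m]}\to\mathbb R_+$. Put $p=1/n$, and let the random set $\mathbf S$ contain each good independently with probability $p$. The *$q$-quantile share* of agent $i$ is
$$\tau_q(V_i)=\min\{t:\Pr(V_i(\mathbf S)\le t)\ge q\}.$$
An allocation is *$q$-fair* if every agent receives at least this value. Let $q_n$ be the supremum of the $q$ for which a $q$-fair allocation exists for every $m$ and every profile of $n$ monotone valuations.

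**Previous results.** Babichenko, Feldman, Holzman and Narayan [1] introduced these shares and proved
$$1/n\le q_n\le(1-1/n)^{n-1}.$$
The upper bound comes from $n-1$ goods and agents who each want a nonempty bundle. Their main theorem gives $q_n\ge1/(2e)$, *assuming* a case of the rainbow Erdős Matching Conjecture. They conjectured that the upper bound is exact, and asked for a polynomial-time algorithm.

Jain, Mizgerd and Ravichandran [2] improved the conditional bound to $1/e$. Unconditionally, they proved feasibility of the $e^{-c}$-quantile of a *thinned* bundle, which contains each good with probability $c/n$. They take $c=1/250$, or $c=1/10$ for large $n$.

To my knowledge, no positive lower bound on $q_n$ independent of $n$ was known unconditionally. The reductions in [1, 2] need the rainbow conjecture with $n$ fixed and the uniformity tending to infinity. Recent results for fixed uniformity, such as [3], do not cover this range.

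**New results.** Both theorems are unconditional.

**Theorem 1.** For every $n$ we have $q_n\ge1/5>1/(2e)$. A $1/5$-fair allocation can be found with probability at least $1-\varepsilon$ using $\mathrm{poly}(n,m,\log(1/\varepsilon))$ value queries and elementary real operations.

**Theorem 2.** There is an absolute constant $n_0$ such that $q_n=(1-1/n)^{n-1}$ for all $n\ge n_0$.

Theorem 2 proves the conjecture of [1] for all but finitely many $n$, with no restriction on the number of goods. The proof does not give an explicit $n_0$, and I do not determine $q_n$ for $3\le n<n_0$.

**Methods and credit.** Section 2 allocates the goods by an auction with artificial money. It is inspired by Richman and poorman games [4] and their use in fair division [5, 6]. Section 3 proves stability for the Poisson case of Feige's $1/e$ inequality. It adapts the chain-insertion method of Vlassis and Thomas [7], on which the proofs [8, 9] of Feige's conjecture rest. Section 4 describes near-extremal instances, using duality in the spirit of [10]. Section 5 applies the auction again to get the exact threshold.

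**Terminology.** The *risk* of an up-set $\mathcal F\subseteq2^{[m]}$ is $\Pr(\mathbf S\notin\mathcal F)$. A system $\mathcal F_1,\dots,\mathcal F_n$ of up-sets, with risks $d_1,\dots,d_n$, is *solvable* if there are pairwise disjoint $S_i\in\mathcal F_i$. Leftover goods can then be assigned arbitrarily. The up-set $\{S:V_i(S)\ge\tau_q(V_i)\}$ has risk less than $q$. So to prove $q_n\ge q$, it suffices to solve every system whose risks are all less than $q$.

After some goods have been allocated, an agent's *residual* up-set consists of the sets of remaining goods that complete her bundle to a member of $\mathcal F_i$. Residual risks are computed with the same $p$.

## 2. An auction

Except in the proof of Theorem 1, assume in this section that $n\ge5$. Put
$$L=-n\ln(1-p)\in[1,1.12],\qquad b=\tfrac74,\qquad c=3b^2=\tfrac{147}{16},\qquad A=6b-1=\tfrac{19}2,$$
and
$$H_0(x)=\begin{cases}0&x\le0,\\ x^2+x&0\le x\le1,\\ 3x-1&1\le x\le b,\\ A-c/x&x\ge b.\end{cases}$$
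Let $y_0=c/L\in[8,c]$. Define the increasing convex function $\chi$ by $\chi(y)=y$ for $y\le y_0$ and $\chi(y)=y_0e^{y/y_0-1}$ for $y\ge y_0$. Set $H=\chi\circ H_0$.

The function $H$ is $C^1$ on $(0,\infty)$, and it is a constant multiple of $e^{-L/x}$ where $H_0\ge y_0$. It has the following properties.

* **(H1)** $H$ is nondecreasing, $3$-Lipschitz, and concave on $[1,\infty)$. It equals $H_0$ on $(-\infty,b]$, and $H<\chi(A)\le8e^{3/16}<9.65$.
* **(H2)** $x^2H'(x)/H(x)\ge L$ for $x\ge1$, with equality for $x\ge30$.

For (H2), the ratio is $3x^2/(3x-1)\ge3/2$ on $[1,b]$ and $c/\min(H_0(x),y_0)$ beyond $b$. Also $H_0(30)>c\ge y_0$.

For a *budget* $u\in[0,n]$ and a *price* $g\ge0$, define
$$\theta=\min\{1,\tfrac45(1-p)g\},\qquad a=1+\theta(u-1),\qquad v=u+pga,\qquad w=v-g.$$
The winner of a good will pay $g$, and each agent will be refunded her fraction $pa$ of this payment. So the new budget is $v$ after losing and $w$ after winning. Since $a$ lies between $1$ and $u$, we have $w\le u\le v$.

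**Lemma 3.** For all $u\in[0,n]$ and $g\ge0$,
$$H(u)\le(1-p)H(v)+pH(w).\tag{1}$$

*Proof.* Assume $g>0$. By convexity of $\chi$, inequality (1) for $H_0$ implies (1) for $H$ at the same $(u,g)$. We work with $H_0$ in all cases except Case 3. Note that
$$(1-p)v+pw=u+pg\theta(u-1),\qquad u-w=g(1-pa).\tag{2}$$

**Case 1: $u\le1$.** First let $w\ge0$. Then $g\le v$, so $v\le u/(1-p)\le5/4$. The right side of (1) minus the left side equals
$$(1-p)\big[(v-u)^2-(v-1)_+^2\big]+p(u-w)^2-pg\theta(1-u)(2u+1).$$
If $v\le1$, the first two terms total at least the variance $p(1-p)g^2$. This suffices because $(1-u)(2u+1)\le9/8$. If $v>1$, then $u\ge4/5$, so $(1-u)(2u+1)\le3/5$. Now the term $p(u-w)^2\ge p(1-p)^2g^2$ alone suffices.

Next let $w<0$, and regard $v,w$ as functions of the price. Choose $g_1\in[0,g)$ with $w(g_1)=0$, and put $g_0=5/(4(1-p))$. Then
$$g_1=v(g_1)\le u/(1-p)<g_0,\qquad v(g_0)=u(1+pg_0)\ge u/(1-p).$$
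The function $v$ is concave on $[0,g_0]$ and nondecreasing afterwards. Hence $v(g)\ge v(g_1)$, and (1) at $g_1$ implies (1) at $g$.

From now on $u>1$, so $1\le a\le u$.

**Case 2: $v\le b$.** The function $H_0$ is convex and nondecreasing on $(-\infty,b]$. Apply Jensen's inequality and (2).

**Case 3: $\theta=1$, and either $w\le0$ or $v\ge10$.** Here $1/u-1/v=pg/v$, so (H2) gives
$$H(u)\le(1-p)^{g/v}H(v).$$
This proves (1) if $w\le0$. If $w>0$, then $(1-p)^{g/v}\le1-p+pw/v$, so it suffices to show $H(w)\ge wH(v)/v$. Since $H(v)/v<1$, this holds for $w\in[0,1]$. It extends to $w\in[1,v]$ by concavity.

In the remaining cases $v>b$, and $\theta=1$ implies $w>0$ and $v<10$. Write $\Delta(x,y)$ for the slope of the chord of $H_0$ over $[x,y]$. Then (1) for $H_0$ is equivalent to
$$\Delta(w,v)\le a\,\Delta(u,v).\tag{3}$$

**Case 4: $u\le b<v$.** We have $\Delta(w,v)\le3$ and $\Delta(u,v)\ge\Delta(b,v)=3b/v$. So it suffices to show $v\le ab$.

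If $\theta=1$, then $g<v$, so $v\le u+pbv$. Hence $v\le u/0.65\le ub=ab$.

If $\theta<1$, then $pg\le5\theta/16$, so $b<v\le u(1+5\theta/16)$. This forces $u>4/3$, and therefore $v\le b(1+\theta/3)\le ab$.

**Case 5: $u>b$.** Now $\Delta(u,v)=c/(uv)$. We use that $H_0(x)\ge3x-1$ for $x\le b$, and $H_0(x)\ge A-c/x$ for $x>0$.

Suppose $\theta=1$, so that (3) reads $\Delta(w,v)\le c/v$. If $w\ge1$, this follows from $\Delta(w,v)\le c/(wv)$. If $0<w<1$, it is equivalent to
$$A-c\le H_0(w)+c(1-w)/v.$$
The left side is $5/16$, and the right side is at least $w+0.9(1-w)$.

Suppose $\theta<1$. Then $u-w\le(1-p)g=5\theta/4\le b(b-1)\theta$. If $w\ge b$, this gives $u-w\le w(u-1)\theta$. That is, $u\le aw$, which is (3). If $w<b$, then
$$H_0(v)-H_0(w)\le A-\frac cv-3w+1=\frac3v\big[(2b-w)(v-w)-(b-w)^2\big].$$
Thus $\Delta(w,v)\le3(2b-w)/v$, and (3) follows from
$$u(2b-w)=u(2b-u)+u(u-w)\le b^2+ub(b-1)\theta\le ab^2.\qquad\square$$

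**Proposition 4.** Let $\beta>0$ satisfy $\beta H(n)<1$. Suppose there are budgets $u_i\ge0$ with $\sum_iu_i=n$ and $d_i\le\beta H(u_i)$ for all $i$. Then the system is solvable.

*Proof.* We allocate the goods one at a time and preserve the hypothesis for the residual system. At the end each risk is $0$ or $1$ and is less than $1$, so it is $0$.

Take any good. Let $x_i$ and $y_i$ be the residual risks of agent $i$ if she does and does not receive it. Then $x_i\le y_i$ and $d_i=px_i+(1-p)y_i$. If some $u_i=n$, all other risks are zero. In that case give the good to $i$ and keep the budgets.

Otherwise define $v_i(g),w_i(g)$ from $u_i$ as above, so that $\sum_iv_i(g)=n+g$. Say that $i$ *objects* to $g$ if $y_i>\beta H(v_i(g))$. By Lemma 3, an objector satisfies $x_i<\beta H(w_i(g))$, and in particular $w_i(g)>0$. For large $g$ every $w_i(g)=u_i-g(1-pu_i)$ is negative, so nobody objects.

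Let $g^*$ be the least price to which nobody objects. If $g^*=0$, give the good to anyone and keep the budgets. Otherwise some agent $i$ objects along a sequence of prices increasing to $g^*$. By continuity, $w_i(g^*)\ge0$ and $x_i\le\beta H(w_i(g^*))$. Give her the good and the budget $w_i(g^*)$, and give each $j\ne i$ the budget $v_j(g^*)$. The hypothesis is preserved. $\square$

**Proof of Theorem 1.** For $n\le4$, apply the union bound to a uniformly random allocation. For $n\ge5$, apply Proposition 4 with $\beta=1/10$ and all $u_i=1$.

For the algorithm, let $t_i$ be the empirical $0.201$-quantile of $O(\log(n/\varepsilon))$ samples of $V_i(\mathbf S)$. By the Dvoretzky–Kiefer–Wolfowitz inequality, with probability at least $1-\varepsilon/2$ every $t_i\ge\tau_{1/5}(V_i)$ and every up-set $\{V_i\ge t_i\}$ has risk at most $0.202$. For $n\le4$, a random allocation then succeeds with probability at least $0.19$, and we repeat.

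For $n\ge5$, start with $u_i=1$ and $\beta=0.101$. Put $\eta=1/(200m)$ and $\zeta=\eta^2/20$. We keep all budgets at least $\eta/2$. For each good, sampling gives nonnegative lower estimates of $x_i,y_i$ with error at most $\zeta$, with total failure probability at most $\varepsilon/2$. Define objections using these estimates. Nobody objects to the price $n^2/\eta$, since all $w_i\le0$ there.

If nobody objects to $0$, give the good to anyone at price $0$. Otherwise find by bisection prices $g^-<g^+\le g^-+\zeta$ such that someone objects to $g^-$ and nobody objects to $g^+$. Sell the good to that objector at price $g^-$. Each $v_i$ is $2$-Lipschitz, so the new risks and budgets satisfy $d_i\le\beta H(u_i)+2\zeta$.

Now replace $u_i$ by $u_i'=(u_i+\eta)/(1+\eta)$ and $\beta$ by $\beta'=(1+\eta)^3\beta$. The formulas for $H$ give $xH'(x)\le2H(x)$ for $x>0$, so
$$\beta'H(u_i')\ge\beta(1+\eta)H(u_i+\eta)\ge\beta H(u_i)+\beta\eta^2\ge d_i.$$
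The invariant is restored. Throughout, $\beta\le0.101e^{0.015}<0.103$, so $\beta H(n)<1$. $\square$

## 3. Stability for Poisson sums

Let $N=(N_j)$ be a finite vector of independent Poisson variables with means $\lambda_j>0$. Let $g_j>0$ be weights, and put
$$\mu=\sum_j\lambda_jg_j,\qquad Y=\sum_jg_jN_j-\mu.$$

**Proposition 5.** Consider a sequence of such data, scaled so that $\sum_j\lambda_j\min(g_j,g_j^2)=1$. Suppose $\Pr(Y\le0)\le1/e+o(1)$. Then, with $J=\{j:g_j\ge1/2\}$,
$$\sum_{j\in J}\lambda_j\to1,\qquad Y-\Big(\sum_{j\in J}N_j-1\Big)\to0\ \text{ in probability}.$$

A *chain* $C$ is a lattice path $0=c_0,c_1,\dots$ whose steps are standard unit vectors. If step $k$ is $e_j$, put $h_k=g_j$. Let $E,E_1,E_2,\dots$ be independent exponential variables of mean $1$. Set $T_k=\sum_{l\le k}h_lE_l$, and let $C(t)=c_k$ for $T_k\le t<T_{k+1}$.

The next lemma is a Poisson version of the chain domination in [7]. It needs no monotonicity of the payoff.

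**Lemma 6.** For every bounded $\psi$, we have $\mathbb E\psi(N)\ge\inf_C\mathbb E\psi(C(\mu))$.

*Proof.* The jump rates of all chains are uniformly bounded. By truncation we may therefore assume $\psi(x)=0$ whenever $\|x\|_1\ge D$, for some integer $D$. Then only the first $D$ steps of a chain matter.

Fix a chain $C$, a time $t>0$ and an index $j$, and write $g=g_j$. Let $f_k$ and $\tilde f_k$ be the densities of $T_k$ and $T_k+gE$, with $f_0=0$. They are evaluated at $t$ unless stated otherwise. Put $\vartheta_k=f_k/\tilde f_k$.

We claim that $0=\vartheta_0\le\vartheta_1\le\cdots$. For $k\ge1$ the density $f_k$ is log-concave, so
$$f_{k+1}(x)/f_k(x)=\mathbb E\,[f_k(x-h_{k+1}E)/f_k(x)]$$
is nondecreasing in $x>0$. Hence $f_{k+1}(t-y)/f_{k+1}(t)\le f_k(t-y)/f_k(t)$ for $y\ge0$. Averaging over $y=gE$ proves the claim.

Let $C^l$ be the chain obtained by inserting a step $e_j$ after $c_l$. Write $\langle\varphi\rangle_C=\mathbb E\varphi(C(t))$. If $\varphi$ vanishes for $\|x\|_1\ge D$, we claim that
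$$\langle\varphi(\cdot+e_j)-\varphi\rangle_C-g\,\partial_t\langle\varphi\rangle_C=\sum_{l=0}^{D-1}(\vartheta_{l+1}-\vartheta_l)\big(\langle\varphi\rangle_{C^l}-\langle\varphi\rangle_C\big).\tag{4}$$

The law of $C(t)$ gives $c_k$ the mass $\pi_k=h_{k+1}f_{k+1}$, and $\partial_t\pi_k=f_k-f_{k+1}$. The law of $C^l(t)$ gives mass

* $\pi_k$ to $c_k$ for $k<l$;
* $g\tilde f_l$ to $c_l$;
* $h_{k+1}\tilde f_{k+1}$ to $c_k+e_j$ for $k\ge l$.

Treat the values $\varphi(c_k)$ and $\varphi(c_k+e_j)$, for $k<D$, as separate variables. The coefficient of $\varphi(c_k+e_j)$ is $\pi_k$ on both sides of (4). The coefficient of $\varphi(c_k)$ is $-\pi_k-g(f_k-f_{k+1})$ on the left and $(\vartheta_{k+1}-\vartheta_k)g\tilde f_k-\vartheta_{k+1}\pi_k$ on the right. These agree because
$$g\tilde f_k+h_{k+1}\tilde f_{k+1}=\Pr(T_k\le t<T_{k+1}+gE)=\pi_k+g\tilde f_{k+1}.$$
This proves (4).

For $s\in[0,1]$ let $\varphi_s(x)=\mathbb E\psi(x+N')$, where $N'$ has independent Poisson coordinates with means $(1-s)\lambda_j$. Put $\Psi_C(s)=\mathbb E\varphi_s(C(s\mu))$ and $\Psi=\min_C\Psi_C$. This is a minimum of finitely many smooth functions.

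The quantity $-\Psi_C'(s)$ is the sum over $j$ of $\lambda_j$ times the left side of (4), with $\varphi=\varphi_s$ and $t=s\mu$. If $C$ attains the minimum at $s$, the right side of (4) is nonnegative. Thus $\Psi$ is Lipschitz with $\Psi'\le0$ almost everywhere. So $\Psi(0)\ge\Psi(1)$, which is the assertion. $\square$

The next lemma is the one-dimensional Grünbaum inequality, with stability.

**Lemma 7.** Let $T=\sum_{l\le k}h_lE_l$ with $k\ge1$ and $h_l>0$. Then $\Pr(T>\mathbb ET)\ge1/e$. For each $\rho<1$ there is $\delta\in(0,0.1)$ such that $\max h_l\le\rho\|h\|_2$ implies $\Pr(T>\mathbb ET)\ge1/e+\delta$.

*Proof.* For any $T$ with a log-concave density, $\Lambda(x)=-\ln\Pr(T>x)$ is convex and $\Lambda(T)$ is exponential with mean $1$. Jensen's inequality gives $\Lambda(\mathbb ET)\le1$. Equality forces $\Lambda$ to be affine on the support. Then $T$ is a shifted exponential and has skewness $2$.

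Our sum is log-concave and has skewness $2\sum h_l^3/\|h\|_2^3\le2\rho$. The log-concave laws with mean $0$ and variance $1$ form a weakly compact set with uniformly exponential tails. The third moment and the mass of $(0,\infty)$ are continuous on this set. Compactness gives $\delta$. $\square$

**Proof of Proposition 5.** View a lattice vector $x$ as a multiset with $x_j$ points at position $g_j$. Let $G(x)$ be its largest point and $R(x)$ the sum of the squares of its other points, with $G(0)=R(0)=0$. Both are nondecreasing in $x$. Write $Y(x)=\sum g_jx_j-\mu$.

Fix $\gamma>0$ and $M\ge1$. Take $\delta$ from Lemma 7 with $\rho=M/\sqrt{M^2+\gamma}$. We claim that
$$\Pr(Y\le0)\ge1/e+\delta\big[\Pr(Y\le0,\ R\ge\gamma)-2\Pr(G>M)\big].\tag{5}$$

By Lemma 6 it suffices to check (5) with $C(\mu)$ in place of $N$. Let $k$ be the first index with $\mathbb ET_k>\mu$. The left side is then $\Pr(T_k>\mu)\ge\Pr(T_k>\mathbb ET_k)\ge1/e$. If it is at least $1/e+\delta$, we are done. Otherwise the chain reaches $c_k$ by time $\mu$ with probability above $1/2$, and Lemma 7 shows that $G(c_k)>M$ or $R(c_k)<\gamma$. In either case the bracket is nonpositive. This proves (5). The same argument gives $\Pr(Y\le0)\ge1/e$ for $N$.

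The scaling gives $\Pr(G(N)>M)\le1/M$. Since $M$ is arbitrary, along our sequence
$$\Pr(Y\le0)\to1/e,\qquad\Pr(Y\le0,\ R\ge\gamma)\to0\quad\text{for every }\gamma>0.\tag{6}$$

Let $\kappa$ be a subsequential weak limit on $[0,\infty]$ of the probability measures $\sum_j\lambda_j\min(g_j,g_j^2)\delta_{g_j}$. We show that $\kappa$ is the unit mass at $1$. Put $\nu(dx)=\kappa(dx)/\min(x,x^2)$ on $(0,\infty)$. If $\epsilon\in(0,1)$ is not an atom of $\kappa$, the points above $\epsilon$ converge in law to a Poisson process with intensity $\nu|_{(\epsilon,\infty)}$.

Suppose $\nu$ is infinite. For small $\epsilon$, there are eventually at least two points above $\epsilon$ with probability over $0.9$. This contradicts (6).

Suppose $\kappa(\{0\})>0$. The sum of squares of the points below $\epsilon$ has mean at least $\kappa(\{0\})-o(1)$ and variance at most $\epsilon^2$. Deleting one point lowers it by at most $\epsilon^2$. So for small $\epsilon$, eventually $R\ge\kappa(\{0\})/2$ with probability over $0.9$. This also contradicts (6).

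Hence $\nu$ is finite and $\kappa(\{0\})=0$. The contribution to $Y$ of the weights below $\epsilon$ is centered, with variance at most $\kappa([0,\epsilon])+o(1)$. Their expected contribution to $R$ obeys the same bound. Letting $\epsilon\to0$, we see that $(Y,R)$ converges in law to $(X-\bar\mu,\bar R)$. Here $X$ and $\bar R$ are the sum and the $R$-value of a Poisson process with intensity $\nu$, and
$$\bar\mu=\int x\,d\nu+\kappa(\{\infty\})\in[1,\infty).$$

By (6) and the portmanteau theorem, $\Pr(X<\bar\mu)\le1/e$ and $\Pr(X<\bar\mu,\ \bar R>0)=0$. The latter forces $\nu((0,\bar\mu/2))=0$. Put $\alpha=\nu([\bar\mu/2,\bar\mu))$ and $\alpha'=\nu([\bar\mu,\infty))$. Then $\alpha/2+\alpha'\le1$, so
$$1/e\ge\Pr(X<\bar\mu)=(1+\alpha)e^{-\alpha-\alpha'}\ge e^{-1}(1+\alpha)e^{-\alpha/2}.$$
Since $1+\alpha>e^{\alpha/2}$ on $(0,2]$, we get $\alpha=0$ and $\alpha'=1$. The formula for $\bar\mu$ now shows that $\nu$ is the unit mass at $\bar\mu$ and that $\kappa(\{\infty\})=0$. The scaling gives $\bar\mu=1$.

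So every subsequential limit $\kappa$ is the unit mass at $1$. Therefore
$$\sum_{j\in J}\lambda_j\to1,\qquad\sum_{j\in J}\lambda_j|g_j-1|\to0,\qquad\sum_{j\notin J}\lambda_jg_j^2\to0.$$
Markov's and Chebyshev's inequalities finish the proof. $\square$

## 4. The structure of unsolvable systems

An up-set is *shifted* if it is closed under replacing a good by an absent good of smaller index. We recall the standard reduction to this case (cf. [11]).

For $j<l$, replace $l$ by $j$ in each member of $\mathcal F_i$ that contains $l$ but not $j$, unless the result is already a member. Do this for all $i$ simultaneously. The operation preserves up-sets and risks. A solution of the new system gives a solution of the old one, after possibly exchanging the goods $j$ and $l$. Iteration terminates, so an unsolvable system may be assumed shifted. Appending irrelevant goods at the end preserves shiftedness, risks and unsolvability.

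A shifted system is solvable whenever there are $S_i\in\mathcal F_i$, not necessarily disjoint, with
$$\sum_i|S_i\cap[t]|\le t\quad\text{for all }t.\tag{7}$$
Indeed, list the pairs $(i,j)$ with $j\in S_i$ in nondecreasing order of $j$. The $r$-th pair has $r\le j$, so we may give good $r$ to its agent in place of $j$.

**Proposition 8.** Let $n\to\infty$ along a sequence of unsolvable shifted systems with $\max_id_i\le1/e+o(1)$. For every fixed $\epsilon>0$, only $o(n)$ agents satisfy
$$\Pr(\mathbf S\in\mathcal F_i,\ \mathbf S\cap[n]=\emptyset)\ge\epsilon.\tag{8}$$

We use two published theorems. Let $\Phi$ be the standard normal distribution function and $\gamma_r$ the standard Gaussian measure on $\mathbb R^r$.

* **Borell [12].** If $U$, $U'$ and $U+U'$ are Borel sets of positive measure, then
$$\Phi^{-1}(\gamma_r(U+U'))\ge\Phi^{-1}(\gamma_r(U))+\Phi^{-1}(\gamma_r(U')).$$
* **Sakhanenko [13].** There is an absolute constant $C_0$ with the following property. Independent centered variables $\xi_1,\dots,\xi_r$ with finite third moments can be coupled with independent centered Gaussians $\xi_j'$ of the same variances so that, for $x>0$,
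$$\Pr\Big(\max_k\Big|\sum_{j\le k}(\xi_j-\xi'_j)\Big|>x\Big)\le C_0x^{-3}\sum_j\mathbb E|\xi_j|^3.$$

Let $n$ be large and put $K=\lfloor\ln n\rfloor$. By padding, assume $m=Mn$ for an integer $M>K$. Call $[Kn]$ the *head* and the other goods the *tail*. All error terms below are uniform in $M$.

**Lemma 9.** There are $\delta_n\to0$ with the following property. Suppose $z_1+\dots+z_n<0$. Let $\mathcal A_i$ be families of subsets of the tail with $\Pr(\mathbf S\setminus[Kn]\in\mathcal A_i)\ge\Phi(-z_i)+\delta_n$. Then there are $S_i'\in\mathcal A_i$ with
$$\sum_i|S_i'\cap[t]|\le t-Kn+nK^{2/5}\quad\text{for all }t>Kn.$$

*Proof.* For $K<j\le M$ let $B_j(S)=|S\cap((j-1)n,jn]|$. All sums over $j$ in this proof start at $K+1$. The variables $B_j(\mathbf S)$ are independent, with mean $1$, variance $\sigma^2=1-p$ and bounded third moment.

Apply Sakhanenko's theorem to $j^{-2/5}(B_j(\mathbf S)-1)$ with $x=1/8$. Since $\sum_{j>K}j^{-6/5}=o(1)$, summation by parts gives a coupling with independent standard Gaussians $Z_j$ such that, with probability $1-o(1)$,
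$$\sum_{j\le k}(B_j(\mathbf S)-1-\sigma Z_j)\le\tfrac14k^{2/5}\quad\text{for all }k.$$

Let $U_i$ be the set of $x\in\mathbb R^{M-K}$ for which some $S'\in\mathcal A_i$ satisfies
$$\sum_{j\le k}(B_j(S')-1-\sigma x_j)\le\tfrac14k^{2/5}-\sum_{j\le k}j^{-3/5}\quad\text{for all }k.\tag{9}$$
The sets $U_i$ and their Minkowski sums are finite unions of polyhedra.

The vector $(Z_j+j^{-3/5}/\sigma)_j$ lies in $U_i$ with probability at least $\Phi(-z_i)+\delta_n-o(1)$. Its mean has Euclidean norm $o(1)$, so its law is within $o(1)$ of $\gamma_{M-K}$ in total variation. For a suitable $\delta_n\to0$ we obtain $\gamma_{M-K}(U_i)\ge\Phi(-z_i)$.

By Borell's theorem, $U_1+\dots+U_{n-1}$ has measure greater than $\Phi(z_n)$. It therefore meets $-U_n$. So there are points of $U_1,\dots,U_n$ with sum zero. Let $S_i'$ be their witnesses in (9).

The right side of (9) is decreasing in $k\ge K$, so it is at most $K^{2/5}/4$. Summing over the agents gives
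$$\sum_i|S_i'\cap[kn]|\le(k-K)n+nK^{2/5}/4.$$
Rounding $t$ up to a multiple of $n$ costs at most $n$, which proves the lemma. $\square$

**Proof of Proposition 8.** Let $I=\{j:n/K<j\le Kn\}$. For a subset $S$ of the head, put
$$\phi_i(S)=\Pr(\mathbf S\in\mathcal F_i\mid\mathbf S\cap[Kn]=S).$$
An *option* for agent $i$ is a pair $(S,z)$ with
$$S\subseteq I,\qquad|S|\le2K,\qquad|z|\le K,\qquad\phi_i(S)\ge\Phi(-z)+\delta_n+n^{-1/2}.$$

*Step 1: a random option.* Put $\lambda_j=(1-K^{-3/5})/n$ for $j\in I$, put $\lambda_j=0$ for the other head goods, and put $\lambda_0=n$. Take independent Poisson variables $N_j$ with these means. Set
$$\mathbf S^*=\{j\in I:N_j\ge1\},\qquad Z=(N_0-n)/\sqrt n,\qquad W=N_1+\dots+N_n.$$

The laws of $\mathbf S^*$ and $\mathbf S\cap[Kn]$ are at total variation distance $o(1)$. Indeed, the head goods outside $I$ contribute at most $1/K$. On $I$ the inclusion probabilities are $p(1+O(K^{-3/5}))$, so the relative entropy is $O(K\cdot K^{-6/5})=o(1)$.

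Also, $\Phi(-Z)$ is independent of $\mathbf S^*$ and asymptotically uniform. The bounds $|\mathbf S^*|\le2K$ and $|Z|\le K$ hold with probability $1-o(1)$. Let $O_i$ be the event that $(\mathbf S^*,Z)$ is an option for $i$. It follows that, uniformly in $i$,
$$\Pr(O_i)\ge1-1/e-o(1),\tag{10}$$
$$\Pr(O_i,\ W=0)\ge\epsilon-o(1)\quad\text{if $i$ satisfies (8)}.\tag{11}$$

*Step 2: there is no fractional solution.* Choose a grid $\Gamma\subseteq[Kn]$ of size $O(K^2)$ such that every $t\in[Kn]$ has a grid point in $[t,\,t+n/(2K)]$. Associate with an option $(S,z)$ the vector
$$\Big(z,\ \big(|S\cap[t]|-\textstyle\sum_{j=1}^t\lambda_j\big)_{t\in\Gamma}\Big).$$
Let $P_i$ be the convex hull of the option vectors of agent $i$. It is nonempty and compact, and its coordinates are bounded in absolute value by $2K$.

We claim that $P_1+\dots+P_n$ misses the nonpositive orthant. Suppose not. By the Shapley–Folkman lemma, a point of the intersection is a sum of points of the $P_i$, all but at most $|\Gamma|+1$ of which are option vectors. Replace the exceptional ones by arbitrary option vectors. This gives options $(S_i,z_i)$ whose vectors sum to at most $O(K^3)$ in every coordinate.

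For $n/K<t\le Kn$ we then have
$$\sum_i|S_i\cap[t]|\le(1-K^{-3/5})\Big(t-\frac n{2K}+1\Big)+O(K^3)\le(1-K^{-3/5})t.$$
For smaller $t$ the left side is zero. In particular, $\sum_i|S_i|\le Kn-nK^{2/5}$.

Moreover $\sum_i(z_i-n^{-1/2})<0$. Apply Lemma 9 to these numbers and to the families of tail sets that complete $S_i$ to a member of $\mathcal F_i$. The resulting sets $S_i\cup S_i'$ satisfy (7). This contradicts unsolvability and proves the claim.

*Step 3: prices.* By strict separation, some linear functional with nonnegative coefficients is positive on $P_1+\dots+P_n$. On option vectors it has the form
$$\sqrt n\,g_0z+\sum_{j\in S}g_j-\sum_{j\ge1}\lambda_jg_j,\qquad g_0\ge0,\quad g_1\ge\dots\ge g_{Kn}\ge0.$$
Let $c_i$ be its minimum on $P_i$, so that $\sum_ic_i>0$. Put $Y=\sum_{j\ge0}g_j(N_j-\lambda_j)$. On the event $O_i$ we have $Y\ge c_i$. Some $c_i$ is positive, so (10) gives $\Pr(Y\le0)\le1/e+o(1)$.

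In particular $Y$ is not identically zero. Discard the indices with $\lambda_jg_j=0$, rescale the functional, and apply Proposition 5. Since $\sum_J\lambda_j\to1$, we have $0\notin J$. Since the weights are nonincreasing, $J$ is an initial segment of $I$, of length $(1+o(1))n$. Hence there are $\xi_n\to0$ such that $|Y-(W-1)|\le\xi_n$ with probability $1-o(1)$.

We have $\Pr(W\le1)\to2/e$, so (10) gives $\Pr(O_i,\ W\le1)\ge1/e-o(1)$. Thus $c_i\le\xi_n$ for every $i$. By (11), $c_i\le-1+\xi_n$ for every agent satisfying (8). Since $\sum_ic_i>0$, there are fewer than $n\xi_n$ such agents. $\square$

## 5. Proof of Theorem 2

The upper bound on $q_n$ was recalled in Section 1. Suppose that for infinitely many $n$ there is an unsolvable system with all $d_i<(1-p)^{n-1}$. We may assume that it is shifted and that $m\ge n$. Choose $\rho=\rho(n)\in[0.95,1)$ with $d_i\le\rho(1-p)^{n-1}$ for all $i$. Put $k=\lfloor n/100\rfloor$ and $\ell=n-k$.

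**A greedy phase.** Let
$$x_{i,t}=\Pr(\mathbf S\notin\mathcal F_i\mid\mathbf S\cap[t]=\{t\}).$$
For $t=1,\dots,\ell$, give good $t$ to an agent who minimizes $x_{i,t}$ among those not yet served. Call this minimum $x_t$, and put $s=p\sum_{t\le\ell}x_t$.

Let $r_i$ denote the residual risks after this phase. The agent served at time $t$ has
$$r_i\le x_t(1-p)^{-(\ell-t)}\le e\,x_t.\tag{12}$$
For each of the $k$ unserved agents, conditioning on the first element of $\mathbf S$ gives
$$d_i=\sum_{t\le\ell}p(1-p)^{t-1}x_{i,t}+(1-p)^\ell r_i.$$
Since $x_{i,t}\ge x_t$, such an agent has
$$r_i\le\rho(1-p)^{k-1}-s.\tag{13}$$

**All $x_t$ are small.** By Proposition 8, some unserved agent $i$ has $\Pr(\mathbf S\in\mathcal F_i,\ \mathbf S\cap[n]=\emptyset)=o(1)$. We know that $d_i\le1/e+o(1)$ and $\Pr(\mathbf S\cap[n]=\emptyset)\to1/e$. Therefore
$$\Pr(\mathbf S\notin\mathcal F_i,\ \mathbf S\cap[n]\ne\emptyset)=o(1).$$
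For $t\le\ell<t'\le n$, monotonicity and shiftedness give
$$x_t\le x_{i,t}\le\Pr(\mathbf S\notin\mathcal F_i\mid\mathbf S\cap[n]=\{t'\}).$$
The $k$ conditioning events are disjoint and have total probability at least $kp/e$, which is bounded away from zero. Hence $\max_tx_t=o(1)$, and so $s=o(1)$.

**The auction.** Set $\beta=\rho/H(n)\ge0.095$, so that $\beta H(n)<1$. Give the agent served at time $t$ the budget $30x_t$. Give each unserved agent the budget $u=n(1-30s)/k$. These budgets sum to $n$. For large $n$ we have $30x_t\le1$ and $30\le u\le n$.

For a served agent, (12) gives
$$\beta H(30x_t)\ge2.85\,x_t\ge r_i.$$
For an unserved agent, the equality in (H2) gives
$$\beta H(u)=\rho(1-p)^{n/u-1}=\rho(1-p)^{k-1}\exp\Big(-\frac{30Lpk}{1-30s}\,s\Big).$$
Since $30Lpk\le0.34$ and $s=o(1)$, this is at least $\rho(1-p)^{k-1}-s$. By (13), it is at least $r_i$.

Proposition 4 now solves the residual system, and hence the original one. This contradiction proves Theorem 2. $\square$

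## References

1. Y. Babichenko, M. Feldman, R. Holzman, V. V. Narayan. *Fair division via quantile shares.* STOC 2024; arXiv:2312.01874.
2. V. Jain, C. Mizgerd, S. Ravichandran. *Thinned quantile shares are universally feasible.* arXiv:2605.04300.
3. C. Chi, S. Sun, Y. Wang. *A proof of the Erdős Matching Conjecture for large matchings via sharp tail probability for sums of i.i.d. nonnegative random variables.* arXiv:2610.16203.
4. A. Lazarus, D. Loeb, J. Propp, W. Stromquist, D. Ullman. *Combinatorial games under auction play.* Games Econom. Behav. 27 (1999).
5. R. Meir, G. Kalai, M. Tennenholtz. *Bidding games and efficient allocations.* Games Econom. Behav. 112 (2018).
6. M. Babaioff, T. Ezra, U. Feige. *Fair-share allocations for agents with arbitrary entitlements.* EC 2021.
7. N. Vlassis, P. S. Thomas. *An exact distribution-free test for means of nonnegative random variables.* arXiv:2607.08415.
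8. Fu, Han, Wang, Yan, Zhang, Zhou. *Sharp small-deviation inequalities for sums of independent nonnegative random variables.* arXiv:2607.23980.
9. Z. Nie, J. Wei. *On Feige's conjecture.* arXiv:2607.24528.
10. N. Alon, P. Frankl, H. Huang, V. Rödl, A. Ruciński, B. Sudakov. *Large matchings in uniform hypergraphs and the conjectures of Erdős and Samuels.* J. Combin. Theory Ser. A 119 (2012), 1200–1215.
11. H. Huang, P.-S. Loh, B. Sudakov. *The size of a hypergraph and its matching number.* Combin. Probab. Comput. 21 (2012).
12. C. Borell. *Inequalities of the Brunn–Minkowski type for Gaussian measures.* Probab. Theory Related Fields 140 (2008), 195–205.
13. A. I. Sakhanenko. *Estimates in an invariance principle.* Trudy Inst. Mat. (Novosibirsk) 5 (1985), 27–44. See also Lemma 5.1 of I. Waudby-Smith, M. Larsson, A. Ramdas, arXiv:2502.06188.
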